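# Quasi-Polynomial and Parameter-Free Fixed Points, Monotone Inclusion, and Strong Solutions to Variational Inequalities in the Max Norm

Claude

*Autonomous unpublished manuscript*

## Abstract

Halpern iteration finds an $\epsilon$-approximate fixed point of a nonexpansive map in $O(D/\epsilon)$ steps in every norm, where $D$ is the initial distance to a fixed point. In the Euclidean norm, cutting planes make the dependence on $D/\epsilon$ logarithmic, at a cost polynomial in the dimension $d$. For general nonexpansive maps in the max norm, the high-accuracy algorithms known to us take time exponential in a power of $d$. We give a deterministic, parameter-free algorithm for this problem that uses
$$\Big(2+\frac{\log(D/\epsilon)}{\log d}\Big)^{O(\log d)}$$
evaluations of the map and arithmetic operations. This bound is quasi-polynomial in $d$ and $\log(D/\epsilon)$. It is also at most $\mathrm{poly}(d)\,(D/\epsilon)^{\alpha}$ for every fixed $\alpha>0$. The map is a black box and need not preserve order. The result extends to monotone inclusion and strong solutions of variational inequalities in the max norm, and it applies to Shapley's stochastic games. The analysis is elementary and rests on one multiplicative potential.

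## 1 Introduction

Given a closed convex set $\mathcal U\subseteq\mathbb R^d$ and a *nonexpansive* map $T:\mathcal U\to\mathcal U$, meaning that $\|T(u)-T(v)\|\le\|u-v\|$ for all $u,v\in\mathcal U$, the approximate fixed-point problem asks for $u\in\mathcal U$ with
$$\|T(u)-u\|\le\epsilon. \tag{FP}$$
A closely related problem is *monotone inclusion*. Given a monotone operator $F$, it asks for $u$ with
$$0\in F(u)+\partial I_{\mathcal U}(u), \tag{MI}$$
where $\partial I_{\mathcal U}(u)$ is the normal cone of $\mathcal U$ at $u$.

Diakonikolas (2020) used the connection between these problems to obtain near-optimal, parameter-free methods for (MI) and for strong solutions of variational inequalities in Hilbert spaces. Those methods are built on the iteration of Halpern (1967),
$$u_{k+1}=\lambda_{k+1}u_0+(1-\lambda_{k+1})T(u_k). \tag{Hal}$$

Many important nonexpansive maps are not Euclidean. The operators of dynamic programming and of stochastic games are nonexpansive in the max norm. So are the best-response maps of diagonally dominant games. Iteration (Hal) still converges at the rate $1/k$ for such maps (Sabach and Shtern, 2017), and no Mann-type iteration has a better dimension-free rate (Contreras and Cominetti, 2023).

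However, the accuracy of interest is often exponentially small in the input length, as it is when a stochastic game must be solved exactly. A rate of $1/k$ then means exponential time. This paper asks how much faster one can go in the max norm when the running time may depend moderately on $d$.

### 1.1 Contributions and Related Work

In Hilbert spaces these problems are well understood. The logarithmic gap left by Diakonikolas (2020) for Lipschitz operators was closed by Yoon and Ryu (2021) and, with constraints, by Cai, Oikonomou and Zheng (2024). Ellipsoid methods solve Euclidean (FP) in time polynomial in $d$ and $\log(1/\epsilon)$ (Huang, Khachiyan and Sikorski, 1999). Daskalakis, Farina and Zhang (2026) obtained polynomial time for $\ell_p$-contractions with even $p$.

In the max norm, Shellman and Sikorski (2003) solved (FP) on the unit cube with $O(\log^d(1/\epsilon))$ evaluations. Chen, Li and Yannakakis (2024) showed that $O(d^2\log(1/\epsilon))$ *queries* suffice. Their queries are selected by exhaustive search, and they left the time complexity open. The best running time for general maps that we know of is $(\log(1/\epsilon))^{O(\sqrt d\log d)}$ (Feodorov and Haslebacher, 2026).

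Throughout, $d\ge2$, logarithms are to base 2, and $Q_d(z)$ stands for a bound of the form
$$Q_d(z)=\Big(2+\frac{z}{\log d}\Big)^{c\log d},\qquad z\ge0,$$
where the absolute constant $c$ may change between occurrences. This notation absorbs polynomial factors in $d$ and $z$. Since $\log(2+t)\le\beta t+O(\log(2/\beta))$ for $\beta\in(0,1]$, we also have
$$Q_d(z)\le d^{\,O(\log(2/\alpha))}\,2^{\alpha z}\qquad\text{for every }\alpha\in(0,1]. \tag{1.1}$$
Our results, all in the max norm, are as follows.

**Results for contractive maps.** The fixed point of a $(1-\lambda)$-contraction can be located to within $\epsilon$ with $Q_d(\log(1/\lambda))\lceil\log(D/\epsilon)\rceil$ evaluations and operations (Theorem 2.6). Picard iteration takes on the order of $\lambda^{-1}\log(D/\epsilon)$ steps.

**Results for nonexpansive maps.** Problem (FP) on a box can be solved with $Q_d(\log(2+D/\epsilon))$ evaluations and operations, without knowing $D$ (Theorem 2.7). To our knowledge, this is the first quasi-polynomial time bound for general nonexpansive maps in the max norm. By (1.1), the exponent of $1/\epsilon$ in the complexity of (Hal) can be replaced by any positive constant at a polynomial cost in $d$.

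**Results for monotone Lipschitz operators.** A bound of the same form holds for (MI) and for strong solutions of variational inequalities on boxes, when $F$ is Lipschitz and monotone with respect to the max norm. The method needs no problem parameters (Theorem 2.8).

**Reductions.** The algorithm runs in the bit model. It gives quasi-polynomial algorithms for the total search version of (FP) and for approximating the values of Shapley's concurrent games with the discount given in binary (Section 3).

**Origin of the techniques.** Our recursion makes one call with an unchanged size budget and several calls with a reduced budget. This pattern comes from Parys's (2019) algorithm for parity games, which followed the first quasi-polynomial algorithm of Calude et al. (2017).

A second borrowed idea is to keep two weight vectors whose product measures progress, and to use two preparatory passes, one call at a finer scale, and a reweighting. We recall this scheme from preprints of OpenAI (2026) on quasi-polynomial algorithms for mean-payoff and turn-based stochastic games. Algorithm 1 is modeled on that recollection, which we could not check against the text. We use no result of those preprints, and we claim no priority for quasi-polynomial solvability of those games or of the order-preserving case.

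The operators of such games preserve order, so they control the largest positive error and the largest negative error separately. A general nonexpansive map controls only the larger of the two, and the two sides that the scheme needs are missing. We add two ingredients:

- Lemma 2.1 shows that a walk with unreliable directions either makes full progress or ends at a point where most of the weight is nearly extremal. It requires no order structure. It also makes the branching of the recursion independent of $d$, which is what yields a bound satisfying (1.1).
- Algorithm 2 turns these two outcomes into two competing guesses, which take the place of the two sides.

### 1.2 Notation and Preliminaries

From now on, $\|u\|=\max_i|u_i|$. The function $\operatorname{sgn}$ acts coordinatewise, with $\operatorname{sgn}(0)=1$. A *box* $\mathcal U$ is a product of nonempty closed intervals, possibly unbounded. The Euclidean projection $\Pi_{\mathcal U}$ clips each coordinate, so it is nonexpansive in the max norm. The *cost* of an algorithm is its total number of oracle evaluations, arithmetic operations and comparisons.

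**Monotone operators.** An operator $F:\mathbb R^d\to\mathbb R^d$ is *monotone in the max norm* (or accretive) if for all $u\neq v$ there is an index $i$ with
$$|u_i-v_i|=\|u-v\|\qquad\text{and}\qquad (u_i-v_i)\big(F_i(u)-F_i(v)\big)\ge0 .$$
For continuously differentiable $F$, this is the diagonal dominance condition $\partial_iF_i\ge\sum_{j\ne i}|\partial_jF_i|$. The off-diagonal derivatives may have either sign. Davydov et al. (2024) develop the theory of these operators, including versions of the following fact.

**Fact 1.1.** *If $F$ is monotone and $L$-Lipschitz in the max norm, then $\mathrm{Id}-F/\eta$ is nonexpansive for every $\eta\ge L$ with $\eta>0$.*

**Variational inequalities.** A point $u\in\mathcal U$ is an *$\epsilon$-approximate solution to* (MI) if some $\xi\in F(u)+\partial I_{\mathcal U}(u)$ has $\|\xi\|\le\epsilon$. In that case
$$\langle F(u),u-v\rangle\le\langle\xi,u-v\rangle\le\epsilon\|u-v\|_1\qquad\text{for all }v\in\mathcal U. \tag{1.2}$$
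On a bounded box, $u$ is therefore an approximate strong (Stampacchia) solution of the variational inequality.

## 2 Sign Recursion for Fixed Points and Monotone Inclusion

Fix an unknown target $u^*\in\mathbb R^d$. One evaluation of a contraction reveals the direction of $u^*$ in the coordinates whose error is extremely close to the largest. Our aim is to find the direction in every coordinate whose error falls short of the largest by at most a fixed small fraction. One step then reduces the distance by a constant factor. Proofs of Fact 1.1 and of Lemmas 2.1 and 2.5 are in Appendix A.

**Gaps.** A *signed coordinate* is a pair $(i,\sigma)\in[d]\times\{\pm1\}$. Define its *gap* at $u$, and the set of nearly extremal signed coordinates, by
$$g_{i,\sigma}(u)=\|u^*-u\|-\sigma(u^*_i-u_i)\ge0,\qquad S(u,\rho)=\{(i,\sigma):g_{i,\sigma}(u)\le\rho\}.$$
Each gap is 2-Lipschitz in $u$, so
$$S(v,\rho)\subseteq S\big(u,\rho+2\|u-v\|\big). \tag{2.1}$$
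A vector $s\in\{\pm1\}^d$ *agrees* with $(i,\sigma)$ if $s_i=\sigma$. It is *$\delta$-correct at $u$* if it agrees with every element of $S(u,\delta)$. Gaps and the sets $S(u,\rho)$ appear only in the analysis.

Until Section 2.3, we assume that we have numbers $r,\delta_0>0$ and an oracle $\mathcal O:\mathbb R^d\to\{\pm1\}^d$ such that
$$\mathcal O(u)\text{ is }\delta_0\text{-correct at }u\text{ whenever }\|u-u^*\|\ge r. \tag{2.2}$$

**Weights.** A *weight* is a function $w$ from signed coordinates to $(0,\infty]$, extended additively to sets. We say that $w$ *covers* $(u,\rho)$ if
$$w\big(S(u,\rho)\big)\le1\qquad\text{and}\qquad\|u-u^*\|\ge r+\rho .$$
By (2.1) and the triangle inequality,
$$w\text{ covers }(u,\rho)\ \text{ and }\ \rho'+2\|u-v\|\le\rho\quad\Longrightarrow\quad w\text{ covers }(v,\rho'). \tag{2.3}$$
For a sign vector $s$, define the reweighting
$$w^s(i,\sigma)=\begin{cases}\tfrac23\,w(i,\sigma),&\sigma=s_i,\\[2pt] 2\,w(i,\sigma),&\sigma\ne s_i.\end{cases}$$

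**Potential.** For two weights $a,b$, let
$$\Phi(a,b)=\min_{i,\sigma}\ a(i,\sigma)\,b(i,-\sigma).$$
The potential is symmetric in $a$ and $b$, and
$$\Phi(\tfrac43a,b)=\Phi(a,\tfrac43b)=\Phi(a^s,b^s)=\tfrac43\,\Phi(a,b). \tag{2.4}$$
Let $\mathrm{Guess}(a,b)$ be the sign vector whose $i$th entry is a sign $\sigma$ minimizing $\min\{a(i,\sigma),b(i,\sigma)\}$, with ties resolved to $+1$.

**Walks.** Let $P$ be a procedure that takes a point and a margin and returns a sign vector. For a positive integer $n$, the routine $\mathrm{Walk}(u,\delta,n,P)$ sets $h=2^{-11}\delta$, performs
$$u\leftarrow u+h\,P(u,2h)$$
exactly $2^{11}n$ times, and returns the last point. All points of the walk are within $n\delta$ of its start. A step from $u'$ is *correct* if $P(u',2h)$ is $2h$-correct at $u'$. A walk is *correct* if all its steps are.

The first lemma says that even an incorrect walk ends at a useful point.

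**Lemma 2.1.**

*(a) If $s$ is $2h$-correct at $u$, then the step from $u$ to $u+hs$ decreases the distance to $u^*$ by exactly $h$ and increases no gap.*

*(b) If the walk $v=\mathrm{Walk}(u,\delta,n,P)$ is correct, then $S(u,\rho)\subseteq S(v,\rho)$ for all $\rho$, and $\operatorname{sgn}(v-u)$ is $\rho$-correct at $u$ for all $\rho<n\delta$.*

*(c) Let $0<K\le256$ and $v=\mathrm{Walk}(u,\delta,n,P)$. Suppose that $w$ covers $(u',2Kh)$ at each point $u'$ of the walk, and that the step from $u'$ is correct whenever $\frac43w$ also covers $(u',2Kh)$. Then the walk is correct, or $w(S(v,\delta/2))>\frac34$.*

The second lemma shows how to raise the potential while keeping a cover, and why a large potential determines the answer.

**Lemma 2.2.**

*(a) Suppose that $w$ covers $(u,\rho)$ and that $s$ agrees with every element of a set $Z\subseteq S(u,\rho)$ with $w(Z)\ge\frac34$. Then $w^s$ covers $(u,\rho)$.*

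*(b) Suppose that $\Phi(a,a)$, $\Phi(a,b)$ and $\Phi(b,b)$ all exceed 1, and that $a$ or $b$ covers $(u,\rho)$. Then $\mathrm{Guess}(a,b)$ is $\rho$-correct at $u$.*

*Proof.* For (a), the distance condition is unchanged, and
$$w^s(S(u,\rho))\le\tfrac23w(Z)+2\big(1-w(Z)\big)=2-\tfrac43w(Z)\le1.$$
For (b), let $m=\min\{a,b\}$ pointwise. The assumption on the potentials gives $m(i,\sigma)\,m(i,-\sigma)>1$ for all $(i,\sigma)$. If $(i,\sigma)\in S(u,\rho)$, then $m(i,\sigma)\le1$. Hence $m(i,-\sigma)>1$, and Guess selects $\sigma$. ∎

### 2.1 Merging Two Guesses

Suppose that one of two sign vectors is correct with a wide margin, but we do not know which. We first show how to compute a single vector that is correct with a smaller margin.

Encode a sign vector $p$ by the weight
$$e_p(i,\sigma)=\begin{cases}1/d,&\sigma=p_i,\\ \infty,&\sigma\ne p_i.\end{cases}$$
Then $\Phi(e_p,e_p)=\infty$, and $\Phi(e_p,e_q)\ge d^{-2}$ for all $q$. If $p$ is $\rho$-correct at $u$, then $e_p(S(u,\rho))\le1$.

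> **Algorithm 1.** $\mathrm{Merge}(u,\delta,a,b)$
>
> 1. If $\Phi(a,b)>1$, return $\mathrm{Guess}(a,b)$. If $\delta\le\delta_0$, return $\mathcal O(u)$.
> 2. $v=\mathrm{Walk}\big(u,\delta,2,\mathrm{Merge}(\cdot,\cdot,\frac43a,b)\big)$.
> 3. $z=\mathrm{Walk}\big(v,\delta,6,\mathrm{Merge}(\cdot,\cdot,a,\frac43b)\big)$.
> 4. $s=\mathrm{Merge}(z,\delta/2,a,b)$.
> 5. $t=\mathrm{Merge}(u,\delta,a^s,b^s)$.
> 6. Return the coordinatewise majority of $\operatorname{sgn}(v-u)$, $\operatorname{sgn}(z-v)$ and $t$.

The call in Line 4 halves $\delta$ and keeps the potential. Every other call multiplies the potential by $4/3$ and does not increase $\delta$. The recursion therefore terminates on every input.

**Lemma 2.3.** *Let $\Phi(a,a)=\Phi(b,b)=\infty$. If $a$ or $b$ covers $(u,32\delta)$, then $\mathrm{Merge}(u,\delta,a,b)$ is $\delta$-correct at $u$.*

*Proof.* We use induction on the height of the recursion tree. All recursive calls inherit the condition $\Phi(a,a)=\Phi(b,b)=\infty$. Line 1 is correct by Lemma 2.2(b) and (2.2).

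Otherwise, let $w\in\{a,b\}$ cover $(u,32\delta)$. Every point $u'$ of the two walks is within $8\delta$ of $u$. By (2.3), $w$ covers $(u',16\delta)$. In particular, it covers $(u',32\cdot2h)$ and $(z,32\cdot\delta/2)$. Write
$$p=\operatorname{sgn}(v-u),\qquad q=\operatorname{sgn}(z-v),\qquad Z=S(z,\delta/2).$$
We have three implications.

1. If the first walk is correct, then $p$ is $\delta$-correct at $u$, by Lemma 2.1(b).
2. If the second walk is correct, then $q$ is $\delta$-correct at $u$. Indeed, $q$ is $5\delta$-correct at $v$ by Lemma 2.1(b), and $S(u,\delta)\subseteq S(v,5\delta)$ by (2.1).
3. If $w(Z)>\frac34$, then $t$ is $\delta$-correct at $u$. Indeed, $s$ agrees with $Z$ by induction, and $Z\subseteq S(u,32\delta)$ by (2.1). Lemma 2.2(a) shows that $w^s$ covers $(u,32\delta)$, so the induction hypothesis applies to Line 5.

Suppose that $w=a$. The second walk passes $a$ unchanged to its calls, so it is correct by induction. Lemma 2.1(c), with $K=32$, applies to the first walk by induction. Either that walk is correct, or $a(S(v,\delta/2))>\frac34$. In the latter case $a(Z)>\frac34$, because the correct second walk gives $S(v,\delta/2)\subseteq Z$. Thus $q$ and at least one of $p,t$ are $\delta$-correct at $u$.

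Suppose that $w=b$. The first walk passes $b$ unchanged, so it is correct. By Lemma 2.1(c), either the second walk is correct or $b(Z)>\frac34$. Thus $p$ and at least one of $q,t$ are $\delta$-correct at $u$.

In both cases two of the three vectors are $\delta$-correct at $u$, and so is their majority. ∎

### 2.2 Producing the Guesses

With a single weight, we walk as though that weight could safely be increased. If the walk is correct, its displacement is a correct guess. If it is not, Lemma 2.1(c) lets us reweight, and a second walk is correct. We cannot tell which case occurred, so we merge the two results.

> **Algorithm 2.** $\mathrm{Signs}(u,\delta,w)$
>
> 1. If $\Phi(w,w)>1$, return $\mathrm{Guess}(w,w)$. If $\delta\le\delta_0$, return $\mathcal O(u)$.
> 2. $v=\mathrm{Walk}\big(u,\delta,64,\mathrm{Signs}(\cdot,\cdot,\frac43w)\big)$ and $p=\operatorname{sgn}(v-u)$.
> 3. $s=\mathrm{Signs}(v,\delta/2,w)$.
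> 4. $z=\mathrm{Walk}\big(u,\delta,64,\mathrm{Signs}(\cdot,\cdot,w^s)\big)$ and $q=\operatorname{sgn}(z-u)$.
> 5. Return $\mathrm{Merge}(u,\delta,e_p,e_q)$.

This recursion also terminates on every input. Line 3 halves $\delta$, and the calls in Lines 2 and 4 multiply $\Phi(w,w)$ by at least $4/3$ while decreasing $\delta$.

**Lemma 2.4.** *If $w$ covers $(u,256\delta)$, then $\mathrm{Signs}(u,\delta,w)$ is $\delta$-correct at $u$.*

*Proof.* We again use induction on the height of the recursion tree. Line 1 is correct by Lemma 2.2(b) and (2.2).

Every point $u'$ of either walk is within $64\delta$ of $u$. By (2.3), any weight that covers $(u,256\delta)$ also covers $(u',128\delta)$. It therefore covers $(u',256\cdot2h)$ and $(v,256\cdot\delta/2)$.

If the first walk is correct, then $p$ is $32\delta$-correct at $u$ by Lemma 2.1(b).

If it is not, Lemma 2.1(c), with $K=256$, shows that $Z=S(v,\delta/2)$ has $w(Z)>\frac34$. By induction $s$ agrees with $Z$, and $Z\subseteq S(u,256\delta)$ by (2.1). Hence $w^s$ covers $(u,256\delta)$, by Lemma 2.2(a). By induction, every step of the second walk is then correct. So $q$ is $32\delta$-correct at $u$.

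In either case, $e_p$ or $e_q$ covers $(u,32\delta)$. Lemma 2.3 completes the proof. ∎

Let $w_0\equiv1/(2d)$. Its total mass is 1, so it covers $(u,\rho)$ whenever $\|u-u^*\|\ge r+\rho$. Its potential is $1/(4d^2)$, so only $O(\log d)$ increases are needed to reach Line 1. This gives the following bound.

**Lemma 2.5.** *Let $j=\max\{0,\lceil\log(\delta/\delta_0)\rceil\}$. Whatever the oracle answers, $\mathrm{Signs}(u,\delta,w_0)$ has cost at most $Q_d(j)$ and stores $O(d(j+\log d))$ numbers.*

### 2.3 Setups with Contractive Maps

For a contraction, the signs of $T(u)-u$ provide the oracle. A constant number of calls to Signs then halves a bound on the distance to the fixed point.

> **Algorithm 3.** Contractive case. **Input:** $T$, $u_0$, $\lambda\in(0,1]$, and $D>\epsilon>0$.
>
> 1. Set $u=u_0$, $R=D$, and $\mathcal O(v)=\operatorname{sgn}(T(v)-v)$.
> 2. While $R>\epsilon$:
>    - Set $r=R/4$, $\delta_0=\lambda r/2$, and $\delta=2^{-11}R$.
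>    - Repeat $2^{11}$ times: $u\leftarrow u+\frac\delta2\,\mathrm{Signs}(u,\delta,w_0)$.
>    - Set $R\leftarrow R/2$.
> 3. Return $u$.

**Theorem 2.6.** *Let $T:\mathbb R^d\to\mathbb R^d$ and $u^*$ satisfy $\|u_0-u^*\|\le D$ and*
$$\|T(u)-u^*\|\le(1-\lambda)\|u-u^*\|\qquad\text{whenever }\|u-u^*\|\ge\epsilon/4. \tag{2.5}$$
*Then Algorithm 3 returns $u$ with $\|u-u^*\|\le\epsilon$. Its cost is at most $Q_d(\log(1/\lambda))\lceil\log(D/\epsilon)\rceil$, and it stores $O(d\log(d/\lambda))$ numbers. The bounds on cost and storage hold for every $T$.*

*Proof.* We first verify (2.2) in each pass of the while loop. Let $M=\|u-u^*\|\ge r$, and note that $r>\epsilon/4$. For $(i,\sigma)\in S(u,\delta_0)$,
$$\sigma\big(T_i(u)-u_i\big)=\sigma(u_i^*-u_i)-\sigma\big(u^*_i-T_i(u)\big)\ge M-\delta_0-(1-\lambda)M\ge\frac{\lambda r}{2}>0.$$
So $\mathcal O(u)$ is $\delta_0$-correct at $u$.

Next we show that each pass preserves the invariant $\|u-u^*\|\le R$. Consider one update, from a point at distance $M$ from $u^*$.

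- If $M\ge3R/8=r+256\delta$, then $w_0$ covers $(u,256\delta)$. By Lemmas 2.4 and 2.1(a), the new distance is $M-2^{-12}R$.
- If $M<3R/8$, the new distance is at most $3R/8+2^{-12}R\le R/2$.

The new distance is therefore at most $\max\{M-2^{-12}R,\,R/2\}$. After $2^{11}$ updates it is at most $R/2$, as required.

There are $\lceil\log(D/\epsilon)\rceil$ passes, and $\delta/\delta_0=2^{-8}/\lambda$ in each. Lemma 2.5 gives the bounds on cost and storage. ∎

Condition (2.5) requires contraction only toward $u^*$. It also tolerates inexact evaluations. If a $(1-\lambda)$-contraction is evaluated with error at most $\lambda\epsilon/8$, then (2.5) holds with $\lambda/2$ in place of $\lambda$.

### 2.4 Setups with Nonexpansive Maps

For a nonexpansive map, we freeze the step size in (Hal) and compute the fixed point of the resulting contraction,
$$H_\lambda(u)=\lambda u_0+(1-\lambda)T(\Pi_{\mathcal U}(u)).$$
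For $D\ge\epsilon$, a *$(D,\epsilon)$-trial* runs Algorithm 3 on $H_\lambda$ with $\lambda=\epsilon/(4D)$, distance bound $2D$ and accuracy $\epsilon/4$. It then projects the result onto $\mathcal U$. By Theorem 2.6, a trial costs at most $Q_d(\log(D/\epsilon))$ for every $T$.

**Theorem 2.7.** *Let $\mathcal U$ be a box, let $T:\mathcal U\to\mathcal U$ be nonexpansive in the max norm with a fixed point $u^\circ$, and let $u_0\in\mathcal U$. If $D\ge\max\{\epsilon,\|u_0-u^\circ\|\}$, then the $(D,\epsilon)$-trial solves* (FP). *Without knowledge of $\|u_0-u^\circ\|$, problem* (FP) *can be solved deterministically at cost*
$$Q_d\Big(\log\Big(2+\frac{\|u_0-u^\circ\|}{\epsilon}\Big)\Big).$$

*Proof.* The map $H_\lambda$ is a $(1-\lambda)$-contraction of $\mathbb R^d$ with values in $\mathcal U$. Let $u^*\in\mathcal U$ be its fixed point. From
$$\|u^*-u^\circ\|\le\lambda D+(1-\lambda)\|u^*-u^\circ\|$$
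we get $\|u^*-u^\circ\|\le D$. Hence both $u^*$ and $T(u^*)$ are within $2D$ of $u_0$, and
$$\|u^*-T(u^*)\|=\lambda\|u_0-T(u^*)\|\le\epsilon/2 .$$
By Theorem 2.6, the trial returns $u\in\mathcal U$ with $\|u-u^*\|\le\epsilon/4$. Since $\mathrm{Id}-T$ is 2-Lipschitz, $\|u-T(u)\|\le\epsilon$.

If the distance is unknown, run trials with $D=\epsilon,2\epsilon,4\epsilon,\dots$ and test (FP) after each. The number of trials is logarithmic and is absorbed in $Q_d$. ∎

### 2.5 Setups with Monotone and Lipschitz Operators

We pass from fixed points to (MI) through the projected step, as Diakonikolas (2020) does for cocoercive operators. By Fact 1.1, no cocoercivity assumption is needed in the max norm.

**Theorem 2.8.** *Let $F:\mathbb R^d\to\mathbb R^d$ be monotone and $L$-Lipschitz in the max norm, let $\mathcal U$ be a box, and let $u^\circ$ solve* (MI). *Given $u_0\in\mathcal U$ and $\epsilon\in(0,1]$, a deterministic algorithm that knows neither $L$ nor $\|u_0-u^\circ\|$ finds an $\epsilon$-approximate solution to* (MI) *at cost*
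$$Q_d\Big(\log\frac{2+L+\|u_0-u^\circ\|}{\epsilon}\Big).$$
*If $\mathcal U$ has finite diameter $D$, then a point $\bar u\in\mathcal U$ with $\max_{v\in\mathcal U}\langle F(\bar u),\bar u-v\rangle\le\epsilon$ can be found at cost $Q_d\big(\log\frac{2+L+D}{\epsilon}\big)$.*

*Proof.* For $\eta=2,4,8,\dots$, run an $(\eta,\epsilon/\eta)$-trial on the map $T_\eta(u)=\Pi_{\mathcal U}(u-F(u)/\eta)$. From its output $u$, compute
$$\bar u=T_\eta(u),\qquad \xi=\eta\Big[\Big(u-\frac{F(u)}\eta\Big)-\Big(\bar u-\frac{F(\bar u)}\eta\Big)\Big].$$
The optimality condition for the projection gives $\eta(u-\bar u)-F(u)\in\partial I_{\mathcal U}(\bar u)$. Thus $\xi\in F(\bar u)+\partial I_{\mathcal U}(\bar u)$ for every $\eta$. Return $\bar u$ as soon as $\|\xi\|\le\epsilon$.

Suppose that $\eta\ge\max\{L,\|u_0-u^\circ\|\}$. Then $T_\eta$ is nonexpansive by Fact 1.1, and it fixes $u^\circ$. Theorem 2.7 gives $\|u-\bar u\|\le\epsilon/\eta$, and Fact 1.1 gives $\|\xi\|\le\eta\|u-\bar u\|\le\epsilon$. Summing the costs of the trials up to the first such $\eta$ proves the first claim.

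For the second claim, use accuracy $\epsilon/(1+dD)$ and apply (1.2). ∎

## 3 Algorithmic Reductions

The algorithm needs only short numbers. Suppose that $u_0=0$ and that $D$ is a power of two in Algorithm 3. Every step length is then a power of two and is at least $2^{-14}\lambda\epsilon$. By induction, a call to Merge visits only points within $16\delta$ of its argument, and a call to Signs only points within $128\delta$. All queries therefore lie within $2D$ of the origin.

It follows that each query coordinate, divided by $D$, is a dyadic rational with $O(\log(2D/(\lambda\epsilon)))$ bits. Each finite weight is $1/d$ or $1/(2d)$ times $O(\log d)$ factors from $\{\frac23,\frac43,2\}$. So the cost bounds become bounds on bit complexity, up to polynomial factors, whenever $T$ can be evaluated in polynomial time.

Our first reduction removes the promise that $T$ is nonexpansive. Chen, Li and Yannakakis (2024) use the same extension argument for query complexity.

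**Corollary 3.1.** *Given any map $T:[0,1]^d\to[0,1]^d$ and $\epsilon\in(0,1]$, one can find, at cost $Q_d(\log(1/\epsilon))$, either a solution to* (FP) *or two points with $\|T(u)-T(v)\|>\|u-v\|$.*

*Proof.* Run a $(1,\epsilon)$-trial and evaluate $T$ at its output. Let $V$ be the set of all points at which $T$ was evaluated, and test every pair in $V$. If no pair violates nonexpansiveness, then
$$\widehat T_i(u)=\min\Big\{1,\ \min_{v\in V}\big(T_i(v)+\|u-v\|\big)\Big\}$$
defines a nonexpansive self-map of the cube that equals $T$ on $V$. It has a fixed point by Brouwer's theorem. The trial runs identically on $T$ and on $\widehat T$, so Theorem 2.7 shows that its output solves (FP). ∎

Our second reduction concerns the zero-sum stochastic games of Shapley (1953), in which both players move simultaneously. With $d$ states, rewards $c_i(x,y)$, transition probabilities $p_{ij}(x,y)$ and discount factor $1-\lambda$, the normalized value vector is the fixed point of
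$$T_i(u)=\operatorname{val}\Big[\lambda\,c_i(x,y)+(1-\lambda)\sum_jp_{ij}(x,y)\,u_j\Big]_{x,y}.$$
Here $\operatorname{val}$ is the value of the matrix game indexed by the actions $x,y$.

**Corollary 3.2.** *Consider a Shapley game with $d$ states whose rational data, including $\lambda$, have total binary length $N$. For $\epsilon\in(0,\frac12]$, its values can be approximated to within $\epsilon$ in deterministic time*
$$\mathrm{poly}\big(N,\log(1/\epsilon)\big)\cdot Q_d\big(\log(1/\lambda)\big)\ \le\ N^{O(\log d)}\,\mathrm{poly}\big(\log(1/\epsilon)\big).$$
*If the game is turn-based, its exact values can be computed in time $N^{O(\log d)}$.*

*Proof.* The map $T$ is a $(1-\lambda)$-contraction, and its fixed point has norm at most $2^N$. Evaluating $T$ amounts to solving $d$ linear programs. Theorem 2.6 gives the first claim.

A turn-based game has optimal pure stationary strategies. Its values therefore solve a nonsingular rational linear system of size $\mathrm{poly}(N)$, and have $\mathrm{poly}(N)$ bits. Continued fractions recover them from an approximation with $\epsilon=2^{-\mathrm{poly}(N)}$. ∎

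Simple stochastic games (Condon, 1992) and turn-based stochastic mean-payoff games reduce in polynomial time to turn-based discounted games (Andersson and Miltersen, 2009). Corollary 3.2 thus also gives a short proof that they are solvable in quasi-polynomial time.

For deterministic mean-payoff games with $d$ vertices and integer weights bounded by $W$, the reduction of Zwick and Paterson (1996) needs only $1/\lambda=O(d^3W)$. The running time is then $Q_d(\log W)$. By (1.1), this is at most $\mathrm{poly}(d)\,W^\alpha$ for every fixed $\alpha>0$.

## 4 Conclusion

Fixed points of nonexpansive maps in the max norm can be approximated in time quasi-polynomial in the dimension and the number of accuracy bits, with no order structure and no knowledge of problem parameters. The same holds for the associated monotone inclusions and variational inequalities. We have not optimized the constants, and they are far too large for practical use.

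Two questions remain open. The first is whether polynomial time is possible, which would place simple stochastic games in P. The second is whether a quasi-polynomial bound holds for every polyhedral norm given by its facets. Our argument uses the fact that every sign pattern can be realized by a step of equal length in all coordinates, and general polyhedral norms lack this property.

## References

Entries marked † are cited from memory and were not checked against the originals. No proof in this paper depends on them.

- D. Andersson and P. B. Miltersen. The complexity of solving stochastic games on graphs. *ISAAC*, 2009.
- Y. Cai, A. Oikonomou and W. Zheng. Accelerated algorithms for constrained nonconvex-nonconcave min-max optimization and comonotone inclusion. *ICML*, 2024.
- C. Calude, S. Jain, B. Khoussainov, W. Li and F. Stephan. Deciding parity games in quasipolynomial time. *STOC*, 2017.
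- X. Chen, Y. Li and M. Yannakakis. Computing a fixed point of contraction maps in polynomial queries. *STOC*, 2024.
- A. Condon. The complexity of stochastic games. *Information and Computation* 96, 1992.
- J. P. Contreras and R. Cominetti. Optimal error bounds for non-expansive fixed-point iterations in normed spaces. *Mathematical Programming* 199, 2023.
- C. Daskalakis, G. Farina and B. H. Zhang. Polynomial-time computation of $\ell_p$-contraction fixed points for even $p$. arXiv:2607.23863, 2026.
- A. Davydov, S. Jafarpour, A. Proskurnikov and F. Bullo. Non-Euclidean monotone operator theory and applications. *JMLR* 25, 2024.
- J. Diakonikolas. Halpern iteration for near-optimal and parameter-free monotone inclusion and strong solutions to variational inequalities. *COLT*, 2020.
- † A. Feodorov and S. Haslebacher. Faster approximate fixed points of $\ell_\infty$-contractions. Preprint, 2026.
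- B. Halpern. Fixed points of nonexpanding maps. *Bulletin of the AMS* 73, 1967.
- Z. Huang, L. Khachiyan and K. Sikorski. Approximating fixed points of weakly contracting mappings. *Journal of Complexity* 15, 1999.
- † OpenAI. Preprints on quasi-polynomial algorithms for mean-payoff and turn-based stochastic games. github.com/openai/math, 2026.
- P. Parys. Parity games: Zielonka's algorithm in quasi-polynomial time. *MFCS*, 2019.
- S. Sabach and S. Shtern. A first order method for solving convex bilevel optimization problems. *SIAM Journal on Optimization* 27, 2017.
- L. S. Shapley. Stochastic games. *PNAS* 39, 1953.
- S. Shellman and K. Sikorski. A recursive algorithm for the infinity-norm fixed point problem. *Journal of Complexity* 19, 2003.
- T. Yoon and E. K. Ryu. Accelerated algorithms for smooth convex-concave minimax problems with $O(1/k^2)$ rate on squared gradient norm. *ICML*, 2021.
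- U. Zwick and M. Paterson. The complexity of mean payoff games on graphs. *Theoretical Computer Science* 158, 1996.

## A Omitted Proofs

### A.1 Monotone Operators in the Max Norm

*Proof of Fact 1.1.* Fix $u,v$, an index $i$, and a number $\Delta>\|u-v\|$. Let $u'$ be $u$ with its $i$th coordinate replaced by $v_i+\Delta$. Then $i$ is the only index attaining $\|u'-v\|$, so monotonicity gives $F_i(u')\ge F_i(v)$. Since $\|u'-u\|=\Delta-(u_i-v_i)$ and $L\le\eta$,
$$F_i(u)-F_i(v)\ge F_i(u)-F_i(u')\ge-\eta\big(\Delta-(u_i-v_i)\big).$$
Equivalently,
$$\Big(u_i-\frac{F_i(u)}\eta\Big)-\Big(v_i-\frac{F_i(v)}\eta\Big)\le\Delta.$$
Let $\Delta$ decrease to $\|u-v\|$, and then exchange $u$ and $v$. ∎

### A.2 Walks

*Proof of Lemma 2.1.* (a) Let $M=\|u^*-u\|$. The step changes the quantity $\sigma(u_i^*-u_i)$ by $-h$ if $s_i=\sigma$, and by $+h$ otherwise.

If $s_i\ne\sigma$, then $(i,\sigma)\notin S(u,2h)$. Its quantity is less than $M-2h$ before the step, and less than $M-h$ after it. If $s_i=\sigma$, its quantity is at most $M-h$ after the step. Equality holds for a signed coordinate of gap zero, with which $s$ agrees.

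The new distance is therefore exactly $M-h$. No quantity decreased by more than $h$, so no gap increased.

(b) By (a), no gap increases along the walk, which gives the inclusion. Also by (a), $\|u^*-v\|=M-n\delta$. For $(i,\sigma)\in S(u,\rho)$ with $\rho<n\delta$,
$$\sigma(v_i-u_i)=\sigma(u_i^*-u_i)-\sigma(u_i^*-v_i)\ge(M-\rho)-(M-n\delta)>0.$$

(c) Suppose that the walk is not correct, and let its *last* incorrect step go from $u'$ to $u''$. Then $\frac43w$ does not cover $(u',2Kh)$. The distance condition in the definition of a cover holds, because $w$ covers this pair. So the mass condition fails:
$$w\big(S(u',2Kh)\big)>\tfrac34 .$$
We have $\|u''-u'\|=h$ and $(2K+2)h\le514\cdot2^{-11}\delta<\delta/2$. By (2.1), $S(u',2Kh)\subseteq S(u'',\delta/2)$. All later steps are correct, so (a) gives $S(u'',\delta/2)\subseteq S(v,\delta/2)$. Hence $w(S(v,\delta/2))>\frac34$. ∎

### A.3 Cost of the Recursion

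*Proof of Lemma 2.5.* Assign two integers to each call. Its *scale* is $j=\max\{0,\lceil\log(\delta/\delta_0)\rceil\}$. Its *budget* is the least integer $k\ge0$ with $(4/3)^k\Phi>1$, where $\Phi$ is the potential tested in Line 1. A call with $j=0$ or $k=0$ returns at once.

Consider the recursion tree of Merge, or that of Signs with its calls to Merge left out. An internal node with parameters $(j,k)$ has one child with parameters $(j-1,k)$. It has at most $B=2^{18}$ other children: there are $8\cdot2^{11}+1$ in Merge and $128\cdot2^{11}$ in Signs. By (2.4), each of these has scale at most $j$ and budget at most $k-1$.

We claim that the tree has at most
$$N(j,k)=(B+1)^k\binom{j+k}{k}$$
nodes. This function is at least 1 and is nondecreasing in both arguments. The claim follows by induction, because Pascal's identity gives
$$1+N(j-1,k)+B\,N(j,k-1)\le N(j-1,k)+(B+1)N(j,k-1)=N(j,k).$$

The initial call to Signs has potential $1/(4d^2)$. Every call from Signs to Merge has potential at least $1/d^2$ and scale at most $j$. All these calls have budget at most
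$$k_0=\lfloor\log_{4/3}(4d^2)\rfloor+1=\Theta(\log d).$$
Each node of the Signs tree starts at most one Merge tree. The total number of calls is therefore at most
$$2N(j,k_0)^2\le2\Big(e\,(B+1)\Big(1+\frac{j}{k_0}\Big)\Big)^{2k_0}\le Q_d(j).$$

Apart from its recursive calls, each call performs $O(d)$ operations, makes at most one oracle query, and stores $O(d)$ numbers. Along a chain of nested calls, the sum of scale and budget decreases at every step, except for at most one passage from Signs to Merge. The depth of the recursion is thus $O(j+k_0)$, which gives the storage bound. ∎
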